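# Collapse forces folding: lower volume bounds for fill-ins with scalar curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miao and Gromov asked whether the boundary metric, the boundary mean curvature and a lower scalar curvature bound give a lower bound for the volume of a compact manifold. For spin manifolds we show that they do, unless the boundary has an orientation-reversing isometric involution τ with M + M∘τ ≤ 0, where M is the lower bound for the mean curvature. In dimension three this condition exactly characterizes the limits of collapsing boundary data. We also prove the sharp bound proposed by Gromov. A spin n-manifold with almost nonnegative scalar curvature, whose boundary has mean curvature at least n−1 and hyperspherical radius at least 1, has volume almost at least that of the unit ball.

## 1. Introduction

Throughout, $n\ge3$ and $m=n-1$. A *fill-in* of a closed oriented Riemannian $m$-manifold $(Y,h)$ is a compact oriented Riemannian manifold $X$ with $\partial X=(Y,h)$. Neither manifold need be connected. The mean curvature $H$ of the boundary is normalized to be $m$ for the unit ball $B^n$.

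Gromov [G] posed two problems. Problem A asks which boundary data admit fill-ins with $\mathrm{Sc}\ge\sigma$. Problem B asks how the data constrain those fill-ins. Its main instance, attributed to P. Miao, is the following.

> **B₁.** Is there a lower bound for $\operatorname{vol}X$ in terms of $(Y,h)$, the mean curvature, and $\sigma$?

The paper [G] ends with a sharp form of this question. Suppose that $\mathrm{Sc}\ge-\varepsilon$, $H\ge n-1$, and $\partial X$ has hyperspherical radius at least 1. Is $\operatorname{vol}X\ge \operatorname{vol}B^n-\delta$, where $\delta\to0$ as $\varepsilon\to0$?

### Previous results

Problem A has seen much progress. Large mean curvature excludes fill-ins [G, SWW, M]. The sharp hyperspherical radius bounds now hold without the spin assumption [WWXZ, JW]. The total mean curvature of spin fill-ins is bounded above, given a lower bound for $H$ [B1, FHH]. These results do not bound the volume from below, and I know of no general result on B₁.

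Two lines of work come closest.

* Yamaguchi–Zhang [YZ] and Huang–Yamaguchi [HY] show that collapse of the inradius produces an isometric involution of the limiting boundary. They assume lower sectional or Ricci curvature bounds and control of the second fundamental form.
* Dong–Song [DS] and Wang–Zhang [WZ] prove stability of the positive mass theorem. This concerns asymptotically flat manifolds, whereas in Gromov's sharp question the curvature, diameter and topology of the boundary are uncontrolled.

### New results

**Theorem 1 (collapse forces folding).** *Let $M$ be a continuous function on $Y$ and let $\sigma\in\mathbb R$. Let $X_i$ be spin fill-ins of $(Y,h_i)$ with*
$$h_i\to h\ \text{in }C^1,\qquad \mathrm{Sc}_{X_i}\ge\sigma,\qquad H_i\ge M-o(1).$$
*Suppose that $\operatorname{vol}X_i\to0$, or only that*
$$\operatorname{vol}\{x\in X_i:\mathrm{Sc}(x)\le\Lambda\}\to0\quad\text{for every }\Lambda. \tag{1}$$
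*Then $(Y,h)$ has a smooth orientation-reversing isometric involution $\tau$ with $M+M\circ\tau\le0$.*

Nothing is assumed about the topology, diameter or inradius of the $X_i$. Arguing by contradiction gives the following answer to B₁.

**Corollary 2.** *Suppose that $(Y,h,M)$ has no such involution. Then for every $\sigma$ there are $v>0$ and $\Lambda<\infty$ such that every spin fill-in with $\mathrm{Sc}\ge\sigma$ and $H\ge M$ satisfies*
$$\operatorname{vol}X\ \ge\ \operatorname{vol}\{\mathrm{Sc}\le\Lambda\}\ \ge\ v .$$
*This applies in each of the following cases:*

* *$h$ is arbitrary and $\int_YM>0$;*
* *$h$ is arbitrary and $\max M+\min M>0$;*
* *$h$ has no nontrivial isometry, and $M$ is arbitrary, however negative.*

In particular $\inf\mathrm{Sc}\le\Lambda$. So the $\theta$-invariant $\sup_X\inf\mathrm{Sc}_X$ of [SWWZ], taken over spin fill-ins, is finite for all these data.

For example, Min-Oo's conjecture is false [BMN], but spin fill-ins of the round sphere with $H\ge\eta>0$ still satisfy $\inf \mathrm{Sc}\le\Lambda(n,\eta)$. A sharp bound is known for the boundary data of sufficiently small spherical caps [ZZ].

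**Theorem 3 (converse).** *Let $n=3$ and let $M$ be smooth. A sequence as in Theorem 1 with $\operatorname{vol}X_i\to0$ exists for some $\sigma$ if and only if $(Y,h)$ has an orientation-reversing isometric involution $\tau$ with $M+M\circ\tau\le0$. When $M\le0$, one can take $h_i=h$ and $H_i=0$.*

The same construction gives collapsing fill-ins of the round sphere with $H=0$ in every dimension. So the strict inequalities in Corollary 2 are needed.

**Theorem 4 (the sharp bound).** *For every $\delta>0$ there is $\varepsilon=\varepsilon(n,\delta)>0$ with the following property. Let $X$ be a compact spin $n$-manifold with $\mathrm{Sc}\ge-\varepsilon$ and $H\ge n-1-\varepsilon$. If there is a $(1+\varepsilon)$-Lipschitz map $\partial X\to S^{n-1}$ of nonzero degree, then*
$$\operatorname{vol}X\ge\operatorname{vol}B^n-\delta .$$

The spin assumption is automatic for $n=3$, and I do not remove it in higher dimensions. The constants in Corollary 2 come from compactness and are not explicit.

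### Method

A Dirac boundary value problem on $X$ defines a contraction $J$ on boundary spinors. The curvature bounds say that the anticommutator of $J$ with the boundary Dirac operator is bounded below.

Under collapse, $J$ converges to a weighted composition operator with a measurable involution (Section 3). The Cauchy–Schwarz inequality for the anticommutator, applied to Green's functions, forces this involution to be Lipschitz, and it is then an isometry (Section 4). Theorem 4 uses the same operator, tested on the first two approximate eigenspinors of the boundary (Section 6).

## 2. The reflection operator

Let $S$ be the complex spinor bundle of $X$, let $D$ be the Dirac operator, and let $\nu$ be the outward unit normal. Clifford multiplication is skew-adjoint, and inner products are linear in the first slot. Unless indicated otherwise, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(Y)$.

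For $\xi\in TY$ put $c(\xi)=\nu\xi$. The boundary Dirac operator $A=\sum_j c(e_j)\nabla^Y_{e_j}$ on $S|_Y$ is self-adjoint and anticommutes with $\nu$. It depends only on the metric and spin structure of $Y$. Let $\omega$ be the Clifford volume element of $X$, so that $\omega=\nu e_1\cdots e_m$ along $Y$.

We use Green's formula and the integrated Lichnerowicz formula [HMZ]:
$$\int_X\langle D\psi,\psi'\rangle-\langle\psi,D\psi'\rangle=(\nu\psi,\psi'), \tag{2}$$
$$\int_X|\nabla\psi|^2+\tfrac14\mathrm{Sc}|\psi|^2-|D\psi|^2=(A\psi,\psi)-\tfrac12\int_YH|\psi|^2. \tag{3}$$

Let $P^\pm=\frac12(1\pm i\nu)$ and fix $\lambda>0$. For each smooth section $\beta$ of $S|_Y$ there are unique smooth spinors $\psi^\pm$ on $X$ with
$$D\psi^\pm=\mp i\lambda\psi^\pm,\qquad P^\pm\psi^\pm=P^\pm\beta\ \text{ on }Y.$$
This is the boundary value problem used by Bär, who proves its well-posedness in [B1, §2]. Define
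$$J\beta=(P^-\psi^++P^+\psi^-)|_Y,\qquad \mathcal N(\beta)=\sum_\pm\int_X|\psi^\pm|^2,\qquad \mathcal E(\beta)=\sum_\pm\int_X|\nabla\psi^\pm|^2 .$$
Thus $\psi^++\psi^-$ has boundary value $\beta+J\beta$.

**Lemma 5.** *The operator $J$ extends to a self-adjoint contraction of $L^2(Y,S)$. It anticommutes with $\nu$ and commutes with $\omega$. Moreover,*
$$\|\beta\|^2-\|J\beta\|^2=2\lambda\,\mathcal N(\beta), \tag{4}$$
$$2\operatorname{Re}(A\beta,J\beta)=\mathcal E(\beta)+\sum_\pm\int_X\big(\tfrac14\mathrm{Sc}-\lambda^2\big)|\psi^\pm|^2+\tfrac12\int_YH\big(|\beta|^2+|J\beta|^2\big). \tag{5}$$

*Proof.* Applying (2) to the pairs $(\psi^\pm,\psi^\pm)$ gives (4). Applying it to $\psi^+(\beta)$ and $\psi^-(\beta')$ gives $(P^+\beta,J\beta')=(J\beta,P^-\beta')$, which implies self-adjointness.

The operator $J$ exchanges the ranges of $P^\pm$, so it anticommutes with $\nu$. For odd $n$, $\omega$ is a scalar. For even $n$ it anticommutes with $D$ and $\nu$, so $\omega\psi^\pm(\beta)=\psi^\mp(\omega\beta)$. In both cases $J\omega=\omega J$.

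Finally, add the identities (3) for $\psi^+$ and $\psi^-$. Since $A$ exchanges the ranges of $P^\pm$, the result is (5). ∎

Lower bounds for $\mathrm{Sc}$ and $H$ therefore give
$$\operatorname{Re}(A\beta,J\beta)\ge-C_0\|\beta\|^2 . \tag{6}$$
Whenever (6) holds, the Hermitian form
$$Q(\beta,\gamma)=\tfrac12(A\beta,J\gamma)+\tfrac12(J\beta,A\gamma)+C_0(\beta,\gamma)$$
is nonnegative on $H^1$. Writing $Q(\beta)=Q(\beta,\beta)$, we have
$$|Q(\beta,\gamma)|^2\le Q(\beta)\,Q(\gamma). \tag{7}$$

**Lemma 6 (compactness).** *Let $\Omega$ be $Y$ or $\mathbb R^m$, exhausted by open sets $\Omega_k$. Let $A_k$ be first-order operators on $\Omega_k$ whose coefficients converge locally uniformly to those of a Dirac operator $A$. Let $J_k$ be contractions of $L^2(\Omega_k)$. Suppose that $(A_k,J_k)$ satisfies (6) on $C_c^\infty(\Omega_k)$ with a fixed $C_0$. Then $\{J_k\beta\}$ is precompact in $L^2_{\rm loc}$ for every $\beta\in C_c^\infty(\Omega)$.*

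*Proof.* Pass to a subsequence along which $u_k=J_k\beta$ converges weakly to some $u$. Let $\zeta$ be a real cutoff function, and let $G$ be a properly supported parametrix of $A$. Put $\gamma_k=G(\zeta^2(u_k-u))$.

The $\gamma_k$ are supported in a fixed compact set and tend weakly to zero in $H^1$. Hence $\|\gamma_k\|\to0$ and $Q_k(\gamma_k)\to0$. By (7), $Q_k(\beta,\gamma_k)\to0$, and so $(u_k,A_k\gamma_k)\to0$.

Since $A_k\gamma_k-\zeta^2(u_k-u)\to0$ in $L^2$, we obtain $\|\zeta(u_k-u)\|\to0$. ∎

## 3. Collapse produces a measurable involution

Assume the hypotheses of Theorem 1 and take $\lambda=1$. After passing to a subsequence, all the $X_i$ induce the same spin structure on $Y$.

Identify the boundary spinor bundles as in [BG], and multiply by the square root of the ratio of the volume forms, which tends to 1 in $C^1$. All the operators then act on one space $L^2(Y,S)$, with the same $\nu$ and $\omega$. The coefficients of $A_i$ converge uniformly to those of $A$.

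By Lemma 6 and a diagonal argument, we may assume that $J_i\to J$ strongly. The limit is a self-adjoint contraction that anticommutes with $\nu$ and commutes with $\omega$.

**Lemma 7.** *For smooth $\beta$, the energies $\mathcal E_i(\beta)$ are bounded and $\mathcal N_i(\beta)\to0$. Consequently $J^2=1$, and*
$$\operatorname{Re}(A\beta,J\beta)\ge\tfrac14\int_YM\big(|\beta|^2+|J\beta|^2\big). \tag{8}$$

*Proof.* Let $\psi$ be $\psi_i^+$ or $\psi_i^-$. By (4) and (5),
$$\int_{X_i}|\psi|^2+|\nabla\psi|^2+(\mathrm{Sc}-\sigma)|\psi|^2\le C.$$
For $T>1$, let $\eta$ be the function $\log(|\psi|/T)/\log T$, truncated to take values in $[0,1]$. Then $|\psi||\nabla\eta|\le|\nabla\psi|/\log T$. Formula (2) for the pair $(\eta\psi,\psi)$ gives
$$2\int_{\{|\psi|\ge T^2\}}|\psi|^2\le 2\int_{X_i}\eta|\psi|^2\le\int_{Y\cap\{|\psi|>T\}}|\psi|^2+\frac{C}{\log T}.$$
The boundary values of $\psi$ converge in $L^2(Y)$. So the right side tends to zero as $T\to\infty$, uniformly in $i$.

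For $\Lambda>\sigma$ we also have
$$\int_{\{|\psi|<T^2\}}|\psi|^2\le T^4\operatorname{vol}\{\mathrm{Sc}\le\Lambda\}+\frac{C}{\Lambda-\sigma}.$$
Let $i\to\infty$, using (1), and then let $T,\Lambda\to\infty$. This proves $\mathcal N_i(\beta)\to0$.

Now (4) shows that $J$ is an isometry, so $J^2=1$. Passing to the limit in (5) gives (8). ∎

**Proposition 8.** *There are a measure-preserving Borel involution $\tau$ of $Y$ and a measurable field of unitary maps $U(y):S_{\tau y}\to S_y$ such that*
$$(J\beta)(y)=U(y)\,\beta(\tau y).$$

*Proof.* Let $L=\ker(J-1)$, so that $L^\perp=\nu L$. Choose a dense sequence $\phi_1,\phi_2,\dots$ in $L$ consisting of elements $\beta+J\beta$ with $\beta$ smooth, and fix Borel representatives.

By Lemma 7, $\phi_j$ is the $L^2$ limit of the boundary values of spinors $\psi_{j,i}$ on $X_i$ with
$$\|\psi_{j,i}\|_{L^2(X_i)}\to0,\qquad\|\nabla\psi_{j,i}\|_{L^2(X_i)}\le C_j .$$
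Let $j,k\le N$, and let $F$ be a smooth compactly supported function on Hermitian $N\times N$ matrices. Consider the one-form
$$e\longmapsto F\big((\langle\psi_{a,i},\psi_{b,i}\rangle)_{a,b\le N}\big)\,\langle e\psi_{j,i},\psi_{k,i}\rangle$$
on $X_i$. All the spinors involved are uniformly bounded on its support. Its divergence is therefore bounded by $C\sum_{a,b}|\psi_{a,i}||\nabla\psi_{b,i}|$, whose integral tends to zero. The divergence theorem gives
$$\int_YF\big((\langle\phi_a,\phi_b\rangle)_{a,b\le N}\big)\,\langle\nu\phi_j,\phi_k\rangle=0. \tag{9}$$

Define $p:Y\to\mathbb C^{\mathbb N\times\mathbb N}$ by $p(y)=(\langle\phi_a(y),\phi_b(y)\rangle)_{a,b}$. Disintegrate the volume of $Y$ into probability measures $\mu_z$ on the fibres $p^{-1}(z)$. Let $L_z$ be the span of the $\phi_j$ in $L^2(\mu_z,S)$. For almost every $z$ the following hold.

1. *$L_z\perp\nu L_z$.* Indeed, (9) says that $\langle\nu\phi_j,\phi_k\rangle$ has conditional expectation zero with respect to $p$.

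2. *$L_z+\nu L_z$ is dense in $L^2(\mu_z,S)$.* Take a countable uniformly dense family of continuous sections. Approximate each one in $L^2(Y)$ by finite combinations of the $\phi_j$ and $\nu\phi_j$, with summable squared errors. These approximations converge in $L^2(\mu_z)$ for almost every $z$.

3. *Evaluation $L_z\to S_y$ is an isometric embedding for every $y\in p^{-1}(z)$.* This holds because all the inner products $\langle\phi_a,\phi_b\rangle$ are constant on the fibre.

Hence $\dim L^2(\mu_z,S)=2\dim L_z\le2\operatorname{rank}S$. So $\mu_z$ consists of one or two atoms.

Suppose there are two atoms $y,y'$, with masses $a,a'$. Then both evaluation maps are unitary isomorphisms. Put $\tau y=y'$ and $\tau y'=y$, and define $U(y)$ by $U(y)\phi(y')=\phi(y)$ for $\phi\in L_z$. Property 1 becomes $aU(y)^{-1}\nu U(y)+a'\nu=0$. Thus $a=a'$ and $\nu U(y)=-U(y)\nu$.

If there is a single atom $y$, put $\tau y=y$, and let $U(y)$ be $1$ on $L_z$ and $-1$ on $\nu L_z$.

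In both cases,
$$U(y)\phi_j(\tau y)=\phi_j(y),\qquad U(y)(\nu\phi_j)(\tau y)=-(\nu\phi_j)(y). \tag{10}$$
The map $\tau$ is measurable because $\delta_{\tau y}=2\mu_{p(y)}-\delta_y$. We extend it by the identity on the exceptional null set. It preserves each $\mu_z$, and hence preserves volume. By (10), $U$ is measurable, and the unitary operator $\beta\mapsto U\,\beta\circ\tau$ agrees with $J$ on a dense subspace. ∎

## 4. The involution is an isometry

From now on we use only Proposition 8, inequality (8), and the facts that $J$ is self-adjoint, $U\nu=-\nu U$ and $U\omega=\omega U$. In particular, (6) and (7) hold.

Let $d$ be the distance on $Y$, truncated at 1. Write $|E|$ for the measure of a set $E$.

### 4.1. The involution is not close to the identity at any small scale

**Lemma 9.** *For every $\theta>0$ there is $\epsilon>0$ such that, for all $y\in Y$ and $r\le\epsilon$,*
$$\big|\{x\in B(y,r):d(x,\tau x)\le\epsilon r\}\big|\le\theta r^m .$$
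*In particular, the fixed set of $\tau$ has measure zero.*

*Proof.* Suppose the estimate fails for $y_k$, $r_k\to0$ and $\epsilon_k\to0$. Use normal coordinates on $B(y_k,\sqrt{r_k})$, dilated by $1/r_k$. Trivialize $S$ by a radially parallel spin frame, so that $\nu$ and $\omega$ are constant matrices. Absorb the square root of the volume density into the spinors.

Then $r_kA$ converges to $A_0=\sum c(e_j)\partial_j$ on $\mathbb R^m$. The compression of $J$ to the coordinate ball has the form $J_k\beta=U_k\,\beta\circ\tau_k$. Here we put $\tau_kx=\infty$ if $\tau x$ lies outside the ball, and $\beta(\infty)=0$. The matrices $U_k$ are unitary up to factors tending uniformly to 1. Inequality (6) holds with constant $C_0r_k$.

Apply Lemma 6 to the spinors $\beta=ve$. Here $e$ runs through an orthonormal basis of constant spinors, and $v$ runs through a countable uniformly dense family of nonnegative functions in $C_c^\infty$. We have $|J_k(ve)|=(1+o(1))\,v\circ\tau_k$. So along a subsequence:

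* $\tau_k\to\tau_\infty$ almost everywhere, with values in $\mathbb R^m\cup\{\infty\}$;
* $U_k\to U_\infty$ almost everywhere on $\{\tau_\infty\ne\infty\}$, where $U_\infty$ is unitary.

The operator $J_\infty\beta=U_\infty\,\beta\circ\tau_\infty$ is a symmetric contraction, and
$$\operatorname{Re}(A_0\beta,J_\infty\beta)\ge0\qquad(\beta\in C^\infty_c). \tag{11}$$
The set $F=\{\tau_\infty x=x\}$ has positive measure. Indeed, up to a null set it contains the upper limit of the rescaled sets that violate the estimate.

Let $W=1_FU_\infty$. By Fubini's theorem, for almost every $\xi\in\mathbb R^m$ the set $\{\xi\cdot(\tau_\infty x-x)=0\}$ agrees with $F$ up to a null set. Fix such a $\xi$, and put
$$J^t\beta=e^{-it\xi\cdot x}J_\infty(e^{it\xi\cdot x}\beta)=e^{it\xi\cdot(\tau_\infty x-x)}J_\infty\beta .$$
As $T\to\infty$, the averages of $J^t\beta$ over $t\in[T,2T]$ and over $t\in[-2T,-T]$ both converge in $L^2$ to $W\beta$. In particular, $W$ is Hermitian.

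Applying (11) to $e^{it\xi\cdot x}\beta$ gives
$$t\operatorname{Re}(ic(\xi)\beta,J^t\beta)\ge-C_\beta .$$
Divide by $|t|$ and take both averages. This gives $\operatorname{Re}(ic(\xi)\beta,W\beta)=0$ for all $\beta$, so $W$ anticommutes with $c(\xi)$.

Thus $W$ anticommutes with $\nu$ and with every $\nu e_j$. It therefore commutes with every $e_j$, and anticommutes with $\omega=\nu e_1\cdots e_m$. But it also commutes with $\omega$. Hence $W=0$, which is impossible because $W$ is unitary on $F$.

The last assertion follows from Lebesgue's density theorem. ∎

### 4.2. The involution cannot tear a ball apart

**Lemma 10.** *For every $a>0$ there are $K,r_0>0$ with the following property. If $r\le r_0$, and $E,F\subset B(y,r)$ are Borel sets of measure at least $ar^m$, then $d(\tau E,\tau F)\le Kr$.*

*Proof.* The constants $c$ and $C$ below may depend on $a$, but not on $K$, $r$ or $y$.

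Let $\Pi_0$ be the projection onto $\ker A$, and let $G$ be the Green operator, so that $AG=1-\Pi_0$. Its kernel satisfies $|k(x,x')|\le Cd(x,x')^{1-m}$. In normal coordinates and a radial frame on $B(y,r)$,
$$k(x,x')=-\frac{c(x-x')}{|S^{m-1}|\,|x-x'|^m}+o\big(|x-x'|^{1-m}\big)\quad\text{uniformly as }r\to0, \tag{12}$$
where $c(x-x')$ denotes Clifford multiplication.

Call a spinor $\alpha$ *admissible* if $\|\alpha\|_{L^1}\le1$ and $\|\alpha\|_{L^\infty}\le Cr^{-m}$. The operator $J$ preserves this class. Sobolev's inequality, with $1/q=1/2+3/(4m)$, gives
$$\|G\alpha\|^2\le C\|\alpha\|_{L^q}^2\le Cr^{3/2-m}.$$
Also $\|\Pi_0\alpha\|\le C$. So for admissible $\alpha$ and $\gamma$,
$$2Q(G\alpha,G\gamma)=(J\alpha,G\gamma)+(G\alpha,J\gamma)+O(r^{3/2-m}). \tag{13}$$

Suppose that $d(\tau E,\tau F)>Kr$, where $K\ge4$. One of the two images, say $\tau E$, has distance at least $Kr/4$ from $B(y,r)$. By Lemma 9, after discarding at most half of $F$ we may assume that $d(x,\tau x)>\epsilon r$ on $F$, where $\epsilon=\epsilon(a)$.

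Choose $\rho\le\epsilon$ so that balls of radius $2\rho r$ have measure at most $ar^m/4$. Partition $B(y,r)$ into boundedly many sets of diameter at most $\kappa\rho r$, where $\kappa\le\frac12$ is a small dimensional constant. Let $E'$ be the largest resulting piece of $E$. Remove the $\rho r$-neighbourhood of $E'$ from $F$, and let $F'$ be the largest piece of what remains. Then
$$|E'|,|F'|\ge cr^m,\qquad d(E',F')\ge\rho r,\qquad d(F',\tau F')\ge\epsilon r/2 .$$

By (12), if $\kappa$ and $r$ are small, there is a multiple $k_0$ of a unitary matrix with
$$|k_0|\ge cr^{1-m},\qquad |k-k_0|\le\tfrac12|k_0|\ \text{ on }F'\times E'$$
in operator norm. Take a constant unit spinor $e$, and put
$$\alpha=\frac{1_{E'}}{|E'|}\,e,\qquad\alpha'=\frac{1_{F'}}{|F'|}\,\frac{k_0e}{|k_0e|}.$$
These spinors are admissible, and $|(G\alpha,\alpha')|\ge cr^{1-m}$.

The spinors $J\alpha$ and $J\alpha'$ vanish outside $\tau E'$ and $\tau F'$ respectively. So (13) and the bound on $k$ give
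$$\begin{aligned}
|Q(G\alpha,GJ\alpha')|&\ge r^{1-m}\big(c-CK^{1-m}-Cr^{1/2}\big),\\
Q(G\alpha)&\le Cr^{1-m}\big(K^{1-m}+r^{1/2}\big),\\
Q(GJ\alpha')&\le Cr^{1-m}.
\end{aligned}$$
Since $m\ge2$, this contradicts (7) when $K$ is large and $r$ is small. ∎

### 4.3. Proof of Theorem 1

**The involution is Lipschitz.** Fix $a$ so that, for small $r$, every ball of radius $r/2$ has measure at least $2ar^m$. Let $v$ be a 1-Lipschitz function and put $u=v\circ\tau$.

Let $B',B''\subset B(y,r)$ be balls of radius at least $r/2$, and let $u',u''$ be medians of $u$ on them. Apply Lemma 10 to $B'\cap\{u\le u'\}$ and $B''\cap\{u\ge u''\}$. This gives $u''-u'\le Kr$, and by symmetry $|u'-u''|\le Kr$.

Summing over dyadic radii, we get $|u(y)-u(y')|\le CKd(y,y')$ for nearby Lebesgue points $y,y'$ of $u$. Apply this to the coordinate functions of an embedding of $Y$ in Euclidean space. It follows that $\tau$ agrees almost everywhere with a Lipschitz map, which we again call $\tau$. By continuity this map is an involution. Its fixed set is closed and has measure zero.

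**The involution is an isometry.** Let $O$ be a ball with $O\cap\tau O=\emptyset$. Such balls cover the complement of the fixed set. For real $v\in C_c^\infty(O)$, put $w=v+v\circ\tau$. Multiplication by $e^{itw}$ preserves $H^1$ and commutes with $J$. Therefore
$$0\le Q(e^{itw}\beta)=Q(\beta)+t\operatorname{Re}(ic(\nabla w)\beta,J\beta)\qquad\text{for all }t\in\mathbb R .$$
The coefficient of $t$ must vanish for every $\beta$, so
$$c(\nabla w)J=-Jc(\nabla w). \tag{14}$$
Hence $J$ commutes with $|\nabla w|^2$. This says that $|\nabla(v\circ\tau)|=|\nabla v|\circ\tau$ almost everywhere.

Using countably many $O$ and $v$, we conclude that $d\tau$ is a linear isometry almost everywhere. So $\tau$ is 1-Lipschitz. Being an involution, it is an isometry, and it is smooth by the Myers–Steenrod theorem.

**The involution reverses orientation.** By (14) and $U\nu=-\nu U$, we have $U\cdot d\tau(\xi)=\xi\cdot U$ for tangent vectors $\xi$. Thus
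$$U\,\nu\,d\tau(e_1)\cdots d\tau(e_m)=-\nu e_1\cdots e_m\,U .$$
Since $U\omega=\omega U$, the frames $(e_j)$ and $(d\tau(e_j))$ have opposite orientations.

**The mean curvature inequality.** If $\beta$ is supported in a ball $O$ as above, then $(A\beta,J\beta)=0$. So (8) gives $\int(M+M\circ\tau)|\beta|^2\le0$. By continuity, $M+M\circ\tau\le0$ everywhere. ∎

## 5. Proof of Theorem 3

Necessity is Theorem 1. For sufficiency, we work in any dimension and assume that the fixed set $F$ of $\tau$ is empty or a hypersurface. This is automatic for surfaces.

Put $M_o=\frac12(M-M\circ\tau)$, so that $M_o\ge M$. If $M\le0$, take $M_o=0$ instead. The metric
$$g=e^{2tM_o(y)/m}(dt^2+h)$$
on $Y\times[-1,1]$ is invariant under the orientation-preserving involution $\iota(y,t)=(\tau y,-t)$.

The quotient $X_\epsilon=(Y\times[-\epsilon,\epsilon])/\iota$ is an oriented manifold with boundary $Y$ and volume $O(\epsilon)$. Its boundary metric is $e^{2\epsilon M_o/m}h$, and its mean curvature is $e^{-\epsilon M_o/m}M_o$. Its curvature is bounded independently of $\epsilon$, except for a cone singularity of angle $\pi$ along $F\times\{0\}$.

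It remains to smooth this singularity. The hypersurface $F$ is totally geodesic, and $M_o$ vanishes on it. So if $s$ is the local signed distance to $F$, then
$$g=ds^2+dt^2+h|_F+O(s^2+t^2).$$
Cut off the smooth error term within distance $\rho\ll\epsilon$ of $F\times\{0\}$. This change is small in $C^0$ and uniformly bounded in $C^2$, so the curvature stays bounded.

Near the singular set, the quotient is now locally the product of $F$ with a flat cone of angle $\pi$. Round off the tip of the cone, keeping rotational symmetry and nonnegative Gauss curvature. This gives smooth fill-ins with a uniform lower scalar curvature bound.

For $n=3$ they are spin because they are orientable. For a reflection of the round sphere they are balls, and hence spin in every dimension. ∎

## 6. Proof of Theorem 4

Consider a sequence of manifolds $X$ that satisfy the hypotheses with $\varepsilon\to0$ and have $\operatorname{vol}X\le\operatorname{vol}B^n$. We suppress the index. We must show that $\operatorname{vol}X\ge\operatorname{vol}B^n-o(1)$.

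After smoothing, the map $f:Y\to S^m\subset\mathbb R^n$ satisfies $|df|\le1+o(1)$ in operator norm. We write $\alpha\approx\alpha'$ when $\|\alpha-\alpha'\|=o(1)$. All constants depend only on $n$.

Let $S_0$ be the spinor module of $\mathbb R^n$. We work in $\operatorname{Hom}(S_0,S)$, which is a direct sum of copies of $S$, with the Hilbert–Schmidt norm. Vectors in $TX$ act on the left, and vectors in $\mathbb R^n$ act on the right. The two actions are skew-adjoint and commute.

Define $J$ with $\lambda=\sqrt\varepsilon$. By (4) and (5), uniformly in $\beta$,
$$\mathcal E(\beta)+\tfrac m2\big(\|\beta\|^2+\|J\beta\|^2\big)\le2\operatorname{Re}(A\beta,J\beta)+o(1)\|\beta\|^2. \tag{15}$$
Since $2\operatorname{Re}(A\beta,J\beta)\le\frac2m\|A\beta\|^2+\frac m2\|J\beta\|^2$, we obtain an approximate form of the eigenvalue bound of [HMZ]:
$$|A|\ge\tfrac m2-o(1). \tag{16}$$

### Step 1. A first approximate eigenspinor

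We claim that, possibly after replacing $f$ by $-f$, there is a smooth section $\phi$ with
$$\|\phi\|^2=|S^m|,\qquad \nu\phi=\phi f,\qquad A\phi\approx\tfrac m2\phi, \tag{17}$$
and such that for each $a\in\mathbb R^n$, writing $f^a=\langle f,a\rangle$,
$$\nabla f^a\cdot\phi\approx\phi\,(a-f^af). \tag{18}$$

Let $\chi\phi=-\nu\phi f$. This is a self-adjoint involution of the kind used in [Br]. Put $f_j=df(e_j)$ and $Z=\frac12(A+\chi A\chi)$. Direct differentiation gives
$$Z\phi=\tfrac12\sum_jc(e_j)\,\phi\,f_jf .$$
So $Z$ is a self-adjoint endomorphism of norm at most $\frac m2+o(1)$. It commutes with $\chi$ and anticommutes with $\nu$.

There are $s\in[0,1]$ and $\phi_0\ne0$ with $A\phi_0=sZ\phi_0$. This is the index argument of [B2], which we recall.

* *Suppose $m$ is even.* Then $\chi$ is the product of the gradings $i\nu$ and $if$. The second grading splits the coefficient bundle into the pullbacks of the half-spinor bundles $\Sigma^\pm$ of $S^m$. The operator $A-Z$ anticommutes with $\chi$. By the Atiyah–Singer theorem, its graded index is
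$$\pm\int_Y\hat A(Y)\,f^*(\operatorname{ch}\Sigma^+-\operatorname{ch}\Sigma^-)=\pm2\deg f\ne0.$$
So we can take $s=1$.

* *Suppose $m$ is odd.* Then $A-2Z=R^{-1}AR$, where $R$ is right multiplication by $f$. On $\operatorname{Hom}(S_0^+,S^+)$, the gauge transformation $R$ is the pullback of a Bott generator of $K^1(S^m)$. By the spectral flow formula [APS], the path $A-sZ$, $0\le s\le2$, has spectral flow $\pm\deg f\neq0$ on this subbundle. So some operator on the path has a kernel. Since $\chi(A-sZ)\chi=-(A-(2-s)Z)$, we may take $s\le1$.

Normalize $\|\phi_0\|=1$. By (16) and the bound on $Z$, we have $s\to1$, and both $\|A\phi_0\|$ and $\|Z\phi_0\|$ tend to $\frac m2$. The same two bounds then give
$$A\phi_0\approx Z\phi_0,\qquad |A|\phi_0\approx\tfrac m2\phi_0,\qquad Z^2\phi_0\approx\tfrac{m^2}4\phi_0 .$$
Let $\phi_1$ be the projection of $\phi_0$ onto the positive spectral subspace of $A$. Replacing $\phi_0$ by $\nu\phi_0$ if necessary, we have $\|\phi_1\|^2\ge\frac12$. Moreover,
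$$A\phi_1\approx\tfrac m2\phi_1,\qquad m\phi_1\approx(A+|A|)\phi_0\approx(Z+\tfrac m2)\phi_0 .$$
The second relation gives $Z\phi_1\approx\frac m2\phi_1$.

Since $A\chi=\chi(2Z-A)$, both approximate eigenvalue equations also hold for $\chi\phi_1$. Let $\phi$ be the larger of $(1\pm\chi)\phi_1$, normalized as in (17). Replacing $f$ by $-f$ changes the sign of $\chi$ and leaves $Z$ unchanged. So we may assume $\chi\phi=\phi$. This proves (17), and also $Z\phi\approx\frac m2\phi$.

From $\nu\phi=\phi f$ we get $c(e_j)\phi f_jf=-e_j\phi f_j$. Therefore
$$\int_Y\sum_j|e_j\phi-\phi f_j|^2\le(2m+o(1))\|\phi\|^2-4(Z\phi,\phi)=o(1).$$
The Clifford relations give the pointwise estimate
$$|\langle f_j,f_k\rangle-\delta_{jk}|\,|\phi|\le C\sum_l|e_l\phi-\phi f_l| .$$
The endomorphisms $df^*df$ of $TY$ and $df\,df^*$ of $f^\perp$ have the same eigenvalues. Hence
$$\nabla f^a\cdot\phi\approx\phi\,(df\,df^*a)\approx\phi\,(a-f^af),$$
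which is (18).

### Step 2. The spinor does not concentrate

We claim that
$$\int_Y(|\phi|^2-1)_+=o(1). \tag{19}$$

Let $\mu=f_*(|\phi|^2\,d\mathrm{vol}_Y)$. This is a positive measure on $S^m$ of mass $|S^m|$. For orthonormal $a,a'\in\mathbb R^n$, let $V=x^a\partial_{a'}-x^{a'}\partial_a$ be the corresponding rotation field. Let $u\in C^\infty(S^m)$ be real.

Apply the self-adjointness of $A$ to the pair $(u\circ f)\phi$ and $\phi aa'$. By (17),
$$\big|\big(c(\nabla(u\circ f))\phi,\ \phi aa'\big)\big|\le o(1)\|u\|_{C^0}.$$
By (17) and (18), the spinor $c(\nabla(u\circ f))\phi$ differs from $\phi f\,\nabla u$ by at most $o(1)\|u\|_{C^1}$ in $L^2$. Here $\nabla u$ is evaluated at $f$. Pointwise,
$$\operatorname{Re}\langle\phi f\,\nabla u,\ \phi aa'\rangle=(Vu)(f)\,|\phi|^2-\langle\phi\Xi,\phi\rangle,\qquad\Xi=f\wedge\nabla u\wedge a\wedge a' .$$
The last term vanishes. Indeed, $\Xi$ anticommutes with $f$, so
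$$\langle\phi\Xi,\phi\rangle=\langle\nu\phi\Xi,\nu\phi\rangle=\langle\phi f\Xi,\phi f\rangle=-\langle\phi\Xi,\phi\rangle .$$
We have shown that
$$\Big|\int Vu\,d\mu\Big|\le\eta\,\|u\|_{C^1},\qquad\eta=o(1). \tag{20}$$

It follows that $\mu$ converges in total variation to the standard measure. We use the argument of Allard's strong constancy lemma [A].

Let $V_k$ be the standard rotation fields, so that $\Delta=\sum V_k^2$. By (20) and the Hahn–Banach theorem,
$$V_k\mu=\mu_k+\sum_lV_l\,\mu_{kl}$$
for signed measures $\mu_k,\mu_{kl}$ of total variation at most $C\eta$. The heat semigroup commutes with the $V_k$ and does not increase total variation. So it suffices to prove a uniform estimate when all these measures are smooth. If $\varrho\ge0$ is the density of $\mu$, then
$$\varrho-1=\sum_k\Delta^{-1}V_k\mu_k+\sum_{k,l}\Delta^{-1}V_kV_l\,\mu_{kl}.$$
Pseudodifferential operators of order at most zero are of weak type $(1,1)$. Therefore $|\{|\varrho-1|>\sqrt\eta\}|\le C\sqrt\eta$. Since $\varrho$ is nonnegative and has mean 1,
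$$\int|\varrho-1|=2\int(1-\varrho)_+\le C\sqrt\eta .$$

Now let $E=\{|\phi|>1\}\subset Y$. We have $|E|\le|S^m|$, and $f$ is $(1+o(1))$-Lipschitz. Hence
$$\int_E|\phi|^2\le\mu(f(E))\le|f(E)|+o(1)\le|E|+o(1).$$
This proves (19).

### Step 3. Two spinors on $X$

By (15) and (17), $\mathcal E(\phi)+\frac m2\|\phi-J\phi\|^2=o(1)$. So $\frac12(\psi^+(\phi)+\psi^-(\phi))$ has energy $o(1)$ and boundary value $\approx\phi$.

Project this spinor radially onto the unit ball in each fibre. The projection is 1-Lipschitz, and by (19) it changes $\phi$ by $o(1)$ in $L^2(Y)$. We obtain a Lipschitz section $\Phi$ on $X$ with
$$|\Phi|\le1,\qquad\int_X|\nabla\Phi|^2=o(1),\qquad\Phi|_Y\approx\phi. \tag{21}$$

Next let $a_1,\dots,a_n$ be an orthonormal basis of $\mathbb R^n$. Put
$$\ell(x)=x^1a_1-x^2a_2,\qquad\beta=\phi\,\ell(f),\qquad b=\|\beta\|^2 .$$
After reordering the basis,
$$b=\int_Y\big((f^1)^2+(f^2)^2\big)|\phi|^2\ \ge\ \tfrac2n|S^m|=2\operatorname{vol}B^n. \tag{22}$$
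By (17) and (18), $c(\nabla f^k)\phi\,a_k\approx\phi\,(f^ka_k-f)$. Subtracting the cases $k=1$ and $k=2$ gives
$$A\beta\approx(\tfrac m2+1)\beta .$$

Put $\kappa=\operatorname{Re}(\beta,J\beta)/b$. Since $\|\beta\|^2+\|J\beta\|^2\ge2\kappa b$, inequality (15) gives $\mathcal E(\beta)\le2\kappa b+o(1)$. In particular, $\kappa\ge-o(1)$.

Let $\psi=\frac12(\psi^+(\beta)+\psi^-(\beta))$, and let $p=\operatorname{Re}(\psi,\beta)=\frac12(1+\kappa)b$. Using $\kappa\le\frac14(1+\kappa)^2$, we get
$$\int_X|\nabla\psi|^2\le\kappa b+o(1)\le\frac{p^2}{b}+o(1),\qquad p\ge\frac b2-o(1),\qquad\|\psi\|^2\le b. \tag{23}$$

### Step 4. The flux inequality

For $0\ne\Theta\in\operatorname{Hom}(S_0,S_x)$, define $I_\Theta:T_xX\to\mathbb R^n$ by
$$\langle I_\Theta e,a\rangle=\frac{\operatorname{Re}\langle e\Theta,\Theta a\rangle}{|\Theta|^2}.$$
This map has operator norm at most 1. Define a spinor-valued one-form by $\Gamma_\Theta(e)=\Theta\,\ell(I_\Theta e)$, and put $\Gamma_0=0$. For an orthonormal basis $(e_i)$ of $T_xX$,
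$$\sum_{i=1}^n|\Gamma_\Theta(e_i)|^2=|\Theta|^2\big(|I_\Theta^*a_1|^2+|I_\Theta^*a_2|^2\big)\le2|\Theta|^2 .$$

The map $\Theta\mapsto\Gamma_\Theta$ is homogeneous of degree one and smooth away from 0, so it is Lipschitz. It is also $\mathrm{Spin}(n)$-equivariant. Hence $|\nabla\Gamma_\Phi|\le C|\nabla\Phi|$.

On $Y$, the identity $\nu\phi=\phi f$ gives $I_\phi\nu=f$ wherever $\phi\ne0$. Thus $\Gamma_\phi(\nu)=\beta$, and (21) gives $\Gamma_\Phi(\nu)\approx\beta$.

Let $\psi_T$ be the radial projection of $\psi$ onto the ball of radius $T$ in each fibre. Apply the divergence theorem to the one-form $e\mapsto\operatorname{Re}\langle\psi_T,\Gamma_\Phi(e)\rangle$. This gives
$$\operatorname{Re}(\psi_T,\Gamma_\Phi(\nu))\le\sqrt{2\operatorname{vol}X}\,\|\nabla\psi\|_{L^2(X)}+CT\sqrt{\operatorname{vol}X}\,\|\nabla\Phi\|_{L^2(X)} .$$
Since $|\psi-\psi_T|\le|\psi|^2/T$ and $|\Gamma_\Phi(\nu)|\le1$, the left side is at least $p-b/T-o(1)$.

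Let $T\to\infty$ so slowly that $T\|\nabla\Phi\|_{L^2(X)}\to0$. By (23),
$$p\le p\,\sqrt{2\operatorname{vol}X/b}+o(1).$$
Since $p$ is bounded away from zero, it follows that $2\operatorname{vol}X\ge b-o(1)$. By (22),
$$\operatorname{vol}X\ge\operatorname{vol}B^n-o(1).\qquad∎$$
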